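# Resurgence of WKB solutions in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Borel transform of the propagator of any meromorphic linear system $\hbar\,dY=A(\hbar)Y$ on a compact Riemann surface, with $A$ polynomial in $\hbar$, is endlessly continuable. No assumption is made on the rank, the turning points or the poles. The singularities met along a path of length $L$ are relative periods of the spectral curve, over classes of norm $O(1+L)$. It follows that the WKB solutions and Voros symbols of equations of any order are resurgent. So are the Rayleigh–Schrödinger series of all rational anharmonic oscillators.

## 1. Introduction

Let $X$ be a compact Riemann surface, and let $A_0,\dots,A_d$ be $N\times N$ matrices of meromorphic 1-forms on $X$. We study
$$\hbar\,dY=(A_0+\hbar A_1+\dots+\hbar^dA_d)\,Y. \tag{1}$$

### 1.1 Previous results

Loday-Richaud and Remy [LR], following Écalle, prove that the formal solutions of a level-one system at an irregular singular point are resurgent in the independent variable. They expand in powers of the coupling and majorize the expansion. In that problem the Borel singularities lie over a finite set.

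Resurgence in the parameter $\hbar$ is the foundational conjecture of exact WKB analysis, due to Voros [V] and Écalle [E]. Here the singularities are periods, and their projection to the Borel plane can be dense. The best previous results that I know are these.

* Hamada [H] describes the singularities locally, away from turning points.
* Écalle's argument is a sketch; see [DP]. Sternin and Shatalov [SS] proposed a proof by an iteration series, but Getmanenko [G] found that their convergence argument fails. Continuation to part of the Riemann surface, for Schrödinger equations, is obtained in [GT].
* Nikolaev [Ni] proves resurgence for **second-order** Schrödinger equations whose quadratic differential has **simple zeros**. For these he also obtains summability and a finer description of the singularities.
* In higher order, Nemes [Ne] proves Borel summability in certain domains when the characteristic equation has the form $\lambda^N=f(x)$. Resurgence in higher rank is expected in the theories of virtual turning points [AKT] and spectral networks [GMN], and in [KoS, §6.1]. To my knowledge it has not been proved.

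We prove endless continuability in every rank, with turning points and poles of any type.

### 1.2 Periods

Let $n$ be the generic number of distinct eigenvalues of $A_0$. Let $T\ne\emptyset$ be a finite set containing the poles of (1) and the points where that number drops. The eigenvalues form an unramified $n$-sheeted cover $\Sigma\to X\setminus T$, with tautological 1-form $\lambda$.

Identify the universal cover $\mathcal U$ of $X\setminus T$ with $\mathbb C$ or the unit disc, with origin $o$. Write $z^{(1)},\dots,z^{(n)}\in\Sigma$ for the points corresponding to $z\in\mathcal U$. For a form or function $\alpha$ on $\Sigma$, write $\alpha_i$ for its pull-back by $z\mapsto z^{(i)}$. Put
$$\phi_i(z)=\int_o^z\lambda_i,\qquad \varphi_i(x,y)=\phi_i(x)-\phi_i(y).$$

Around the points $p\in T$ choose disjoint coordinate discs $|w|<2$ avoiding the image of $o$, and put $\mathbb D_p=\{0<|w|\le1\}$. Call two local sheets *confluent at $p$* if
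$$\lambda_i-\lambda_j=O(|w|^{\theta})\,dw/w\quad\text{for some }\theta>0.$$
Let $\Sigma^\flat$ be $\Sigma$ with confluent sheets identified over each $\mathbb D_p$. The group
$$\Gamma=H_1(\Sigma^\flat,\{o^{(1)},\dots,o^{(n)}\};\mathbb Z)/\text{torsion}$$
is a lattice of finite rank. Fix a norm on $\Gamma\otimes\mathbb R$.

Integration of $\lambda$ defines a homomorphism $Z:\Gamma\to\mathbb C$ (see §2). Here a change from sheet $i$ to sheet $j$ at $w\in\mathbb D_p$ contributes $\int_w^p(\lambda_i-\lambda_j)$. For $x,y\in\mathcal U$ define the **finite** set
$$\mathcal Z_R(x,y)=\{\phi_j(x)-\phi_k(y)+Z(\beta):\ 1\le j,k\le n,\ \ \partial\beta=o^{(j)}-o^{(k)},\ \ \|\beta\|\le R\}.$$
Its elements are actions of paths on the spectral curve that may change sheet at points of $T$.

### 1.3 Results

Let $U(x,y;\eta)$ be the fundamental solution of (1) on $\mathcal U$, with $\eta=1/\hbar$ and $U(y,y;\eta)=I$. Its Borel transform
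$$\widehat U(x,y,\xi)=\int_1^\infty e^{-\xi\eta}\,U(x,y;\eta)\,d\eta$$
is holomorphic near $(o,o,\xi_0)$ for each $\xi_0>0$. Throughout, $Q\subset\mathcal U$ is an arbitrary closed disc centred at $o$.

**Theorem A.** There is a constant $C$, depending only on $A_0$, $T$ and $Q$, with the following property. The germ $\widehat U$ continues analytically along every 1-Lipschitz path $(x,y,\xi):[0,L]\to Q\times Q\times\mathbb C$ that starts at a point $(o,o,\xi_0)$ with $\xi_0>0$ and satisfies
$$\xi(\tau)\notin\mathcal Z_{C(1+\tau)}(x(\tau),y(\tau))\qquad(0\le\tau\le L). \tag{2}$$

For $d=1$, $\widehat U$ solves $\partial_x\widehat U+A_0\partial_\xi\widehat U=A_1\widehat U$ with polar Cauchy data, so Theorem A is a global form of Hamada's theorem for this system. The linear bound on $\|\beta\|$ is an analytic counterpart of the support property of Kontsevich and Soibelman.

For a formal series $f=\sum f_k\hbar^k$ put $\widehat f=\sum_{k\ge1}f_k\zeta^{k-1}/(k-1)!$. Let $\Omega=(\Omega_t)_{t\ge0}$ be an increasing, right-continuous family of finite subsets of $\mathbb C$, empty for small $t$. A path $\zeta(t)$ from $0$, parametrized by arc length, is *allowed* if $\zeta(t)\notin\Omega_t$ for all $t$. The series $f$ is *$\Omega$-resurgent* if $\widehat f$ converges and continues along all allowed paths. It is *resurgent* if this holds for some $\Omega$. This is equivalent to endless continuability of $\widehat f$ [KaS, §2].

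Suppose that $A_0$ is generically diagonalizable; repeated eigenvalues are permitted. Then there are unique matrices $W_i(x,y)$ of formal power series in $\hbar$ such that $e^{\varphi_i/\hbar}W_i$ solves (1) in $x$ and $\sum_iW_i(y,y)=I$ (see §6). These are the *WKB solutions normalized at $y$*.

**Theorem B.** Suppose that $A_0$ is generically diagonalizable. There are $r,C'>0$ such that, for all $x,y\in Q$, the series $W_i(x,y)$ is $\Omega$-resurgent with
$$\Omega_t=\emptyset\quad(t<r),\qquad \Omega_t=\varphi_i(x,y)-\mathcal Z_{C'(1+t)}(x,y)\quad(t\ge r).$$
If $A_1,\dots,A_d$ depend holomorphically on a parameter, with poles in $T$, then $r$ and $C'$ are locally uniform in the parameter and all the continuations are holomorphic in it.

When $n=N$, continuation along a loop in $\Sigma$ multiplies a WKB solution by $e^{\oint\lambda/\hbar}\,\mathsf V$, where $\mathsf V\in\mathbb C[[\hbar]]$. We call $\mathsf V$ the *Voros symbol* of the loop.

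**Corollary C.**

1. If $n=N$, every Voros symbol is $\Omega$-resurgent, where $\Omega_t$ consists of closed periods $Z(\beta)$ with $\partial\beta=0$ and $\|\beta\|=O(1+t)$.
2. Consider $(\hbar\partial_x)^N\psi+\sum_{k<N}a_k(\hbar\partial_x)^k\psi=0$, with $a_k\in\mathbb C(x)[\hbar]$ and generically distinct characteristic roots. For each WKB solution $\psi$ normalized by $\psi(y)=1$, the series $e^{-\varphi_i(x,y)/\hbar}\psi(x)$ is resurgent, for all $x,y\in\mathcal U$.

**Theorem D.** Let $V$ be a rational function with $V(x)=x^2+O(x^3)$ at $0$. For each $k\ge0$, the Rayleigh–Schrödinger series $E_k(\hbar)=2k+1+\cdots$ of
$$-\hbar^2\psi''+V\psi=\hbar E\psi$$
is resurgent.

For $V=x^2+x^4$ these are the Bender–Wu series [BW]. They involve a double turning point, which the hypothesis of [Ni] excludes.

**What is not proved.** I prove no exponential bound at infinity, and so I do not claim Borel summability. The sets above are upper bounds for the singular sets. For $n\ge3$ they are probably not minimal, because all sheets are confluent at a turning point that is not a pole.

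### 1.4 Method

As in [LR], we expand in the coupling between eigenspaces. The $m$-th term is an integral over an $m$-simplex. To continue it we deform the simplex by a flow that respects its faces, as [S] and [KaS] do for convolutions. The difficulty is to do this for all $m$ while keeping the volume below $K^m/m!$.

We regard a point of any of the simplices as a path labelled by sheets, and construct a single flow on labelled paths. It is governed by a *defect*, which measures changes of label without counting them. If the defect is large, the action can be moved in any direction at bounded cost (Lemma 2). If it is small, the action is close to a period (Lemma 4). The flow is Lipschitz in the labelling for the Hamming distance, and this gives the volume bound.

## 2. Geometry of the spectral cover

Choose a smooth nowhere vanishing vector field $\mathbf e$ on $X\setminus T$, equal to $(w/|w|)^{k_p}\,w\partial_w$ on each $\mathbb D_p$ for some $k_p\in\mathbb Z$. This is possible because the tangent bundle of an open Riemann surface is trivial. We write real tangent vectors as $c\,\mathbf e$ with $c\in\mathbb C$.

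The metric $|c\,\mathbf e|=|c|$ equals $|dw/w|$ on $\mathbb D_p$, so it is complete. Lift $\mathbf e$ and the metric to $\mathcal U$, and put $f_i=\lambda_i(\mathbf e)$. In the coordinate of $\mathcal U$, the field $\mathbf e$ is a smooth nonvanishing function.

A closed form on $\Sigma$ that agrees on identified sheets has local primitives on $\Sigma^\flat$. It therefore defines a homomorphism on $\Gamma$.

Near $p$, let $\lambda_i^{\rm av}$ be the mean of the $\lambda_j$ over the sheets confluent with $i$, including $i$. Multiply $\int_p^w(\lambda_i-\lambda_i^{\rm av})$ by a cutoff equal to $1$ on $\mathbb D_p$ and supported in $|w|<2$. This defines a smooth function $F$ on $\Sigma$ that vanishes over $o$. The form $\lambda-dF$ agrees on identified sheets, and
$$Z(\beta)=\int_\beta(\lambda-dF).$$

Every homomorphism $\Gamma\to\mathbb Z$ is given by a smooth closed real form on $\Sigma$ that agrees on identified sheets and is a locally constant multiple of $d\arg w$ over each $\mathbb D_p$. To see this, represent the homomorphism by a map $\Sigma^\flat\to\mathbb R/\mathbb Z$ vanishing over $o$. The part of $\Sigma^\flat$ over $\mathbb D_p$ is a finite cover of $\mathbb D_p$. After a homotopy, the map is therefore a rational multiple of $\arg w/2\pi$ on each component of that part. Pull the map back to $\Sigma$, smooth it without changing it over $o$ or the $\mathbb D_p$, and differentiate.

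Let $\alpha^\nu$ be such forms for a basis of $\operatorname{Hom}(\Gamma,\mathbb Z)$. Since all norms are equivalent, we may take $\|\beta\|=\max_\nu|\int_\beta\alpha^\nu|$. From now on, $\alpha$ denotes $\lambda$ or one of the $\alpha^\nu$.

**Lemma 1.** There are $M\ge1$ and $\varepsilon_0>0$ such that the following hold on all of $\mathcal U$.

(a) For each constant $|c|\le1$, the functions $g_i=\alpha_i(c\,\mathbf e)$ satisfy
$$|g_i-g_j|+|d(g_i-g_j)|\le M|f_i-f_j|.$$

(b) If $|f_i-f_j|(z)<\varepsilon_0$, then $z^{(i)}=z^{(j)}$ in $\Sigma^\flat$ and $|F_i-F_j|(z)\le M|f_i-f_j|(z)$.

*Proof.* The statements descend to $X\setminus T$. Outside the $\mathbb D_p$ they follow from compactness, since $f_i\ne f_j$ for $i\ne j$.

On $\mathbb D_p$ and for $i\ne j$, the form $\lambda_i-\lambda_j$ is $dw/w$ times a nonvanishing Puiseux series. If $\theta$ is its leading exponent, then
$$|f_i-f_j|\asymp|w|^\theta,\qquad |d(f_i-f_j)|=O(|w|^\theta).$$
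This proves (a) for $\lambda$.

If $\theta>0$, the sheets are identified, $\alpha^\nu_i=\alpha^\nu_j$, and $F_i-F_j=\int_p^w(\lambda_i-\lambda_j)=O(|w|^\theta)$. If $\theta\le0$, then $|f_i-f_j|$ is bounded below, while $\alpha_i^\nu(c\,\mathbf e)$ and its differential are bounded. The remaining claims follow. ∎

## 3. Labelled paths

A *labelling* is a step function $\sigma:[0,1]\to\{1,\dots,n\}$, taken up to finite sets. A *labelled path* is a pair $(\gamma,\sigma)$ with $\gamma:[0,1]\to\mathcal U$ Lipschitz. **No constant in §§3–4 depends on the number of steps of $\sigma$.**

A dot denotes $d/ds$. Let $a(s)$ be the length of $\gamma|_{[0,s]}$ in the metric of §2. Put
$$S_\alpha(\gamma,\sigma)=\int_0^1\alpha_{\sigma(s)}(\dot\gamma(s))\,ds,\qquad S=S_\lambda .$$

Suppose $\sigma=i_k$ on $(s_k,s_{k+1})$, where $0=s_0\le\dots\le s_{m+1}=1$. Since $\alpha$ is closed, the variation of $S_\alpha$ along the field $v(s)\,\mathbf e(\gamma(s))$ is
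$$dS_\alpha[v]=\sum_{k=0}^m\Big[\alpha_{i_k}\big(v(s)\,\mathbf e(\gamma(s))\big)\Big]_{s_k}^{s_{k+1}} .$$
This makes sense for every function $v:[0,1]\to\mathbb C$. It is real-linear in $v$, and complex-linear when $\alpha=\lambda$.

Let $g_i=\alpha_i(c\,\mathbf e)$. If $s<t$ are different from all the $s_k$, then
$$dS_\alpha[c1_{[s,t]}]=g_{\sigma(s)}(\gamma(s))-g_{\sigma(t)}(\gamma(t))+\int_s^t dg_{\sigma(u)}(\dot\gamma(u))\,du. \tag{3}$$
Indeed, both sides equal $\sum_{s<s_k<t}(g_{i_{k-1}}-g_{i_k})(\gamma(s_k))$. Formula (3) also holds for $s=0$ with the first term omitted, and for $t=1$ with the second term omitted.

On the triangle $0<s<t<1$ define
$$G(s,t)=(f_{\sigma(s)}-f_{\sigma(t)})(\gamma(t)),\qquad d\mu=e^{-2M(a(t)-a(s))}\,da(s)\,da(t).$$
Put $c(s,t)=\overline{G(s,t)}/|G(s,t)|$ if $\sigma(s)\ne\sigma(t)$, and $c(s,t)=0$ otherwise. The **defect** and the **steering field** of $(\gamma,\sigma)$ are
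$$D=\int|G|\,d\mu,\qquad v(u)=\int c(s,t)\,1_{[s,t]}(u)\,d\mu(s,t). \tag{4}$$
From now on $v$ denotes this function. We have $v(0)=v(1)=0$ and
$$\dot v(u)=\dot a(u)\left(\int_u^1c(u,t)e^{-2M(a(t)-a(u))}da(t)-\int_0^uc(s,u)e^{-2M(a(u)-a(s))}da(s)\right). \tag{5}$$
Since $M\ge1$, formulas (4) and (5) give $|v|\le1$ and $|\dot v|\le\dot a$.

**Lemma 2.** We have $|dS[v]|\ge D/2$. For every $\kappa\in\mathbb C$ we have $|dS_\alpha[\kappa v]|\le(M+1)|\kappa|D$.

*Proof.* For $|c|\le1$, rewrite (3) as
$$dS_\alpha[c1_{[s,t]}]=(g_{\sigma(s)}-g_{\sigma(t)})(\gamma(t))+\int_s^t d(g_{\sigma(u)}-g_{\sigma(s)})(\dot\gamma(u))\,du. \tag{6}$$
By Lemma 1(a), the first term is at most $M|G(s,t)|$ in modulus, and the second is at most $M\int_s^t|G(s,u)|\,da(u)$. The $\mu$-integral of the latter bound is
$$M\iint_{s<u}|G(s,u)|\left(\int_u^1e^{-2M(a(t)-a(s))}da(t)\right)da(s)\,da(u)\le \frac D2 .$$

We may assume $|\kappa|=1$. Take $c=\kappa\,c(s,t)$ in (6) and integrate against $\mu$. This gives the second claim. For $\alpha=\lambda$ and $\kappa=1$, the first term of (6) is exactly $|G(s,t)|$. Hence $|dS[v]-D|\le D/2$, which gives the first claim. ∎

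To move the endpoints, fix a smooth nonincreasing function $\chi$ with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. Put
$$\omega_0(s)=(1-s)\,\chi(a(s)),\qquad\omega_1(s)=s\,\chi(a(1)-a(s)).$$

**Lemma 3.** If $\gamma$ has its endpoints in $Q$, then $dS_\alpha[c\,\omega_0]$ and $dS_\alpha[c\,\omega_1]$ are $O(|c|)$, with a constant independent of $(\gamma,\sigma)$.

*Proof.* We have $\omega_1=\int1_{[s,1]}\,d\omega_1(s)$, and $d\omega_1$ is an absolutely continuous probability measure carried by $\{a(1)-a(s)\le1\}$. For such $s$, the arc $\gamma|_{[s,1]}$ has length at most $1$ and lies in the closed 1-neighbourhood of $Q$, which is compact. Apply (3) with $t=1$. The case of $\omega_0$ is symmetric. ∎

**Lemma 4.** There is a constant $C_0$ such that for every $\delta>0$ there is $\varepsilon>0$ with the following property. If $\gamma$ goes from $y\in Q$ to $x\in Q$ and $D(\gamma,\sigma)<\varepsilon$, then
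$$\operatorname{dist}\big(S(\gamma,\sigma),\mathcal Z_R(x,y)\big)<\delta,\qquad\text{where } R=C_0+\max_\nu|S_{\alpha^\nu}(\gamma,\sigma)|.$$

*Proof.* Reparametrize by arc length, on $[0,\ell]$. This changes neither $D$ nor $S_\alpha$. Choose $\ell_0\le1$, depending on $\delta$ and $Q$, so that $\ell\le\ell_0$ implies $|S-\varphi_1(x,y)|<\delta$. Since $\varphi_1(x,y)\in\mathcal Z_0(x,y)$, we may assume $\ell>\ell_0$.

Divide $[0,\ell]$ into intervals $I_l=[(l-1)h,lh]$ with $\ell_0/2\le h\le\ell_0$. Choose $u_l\in I_l$ independently and uniformly at random, and put $\sigma^*=\sigma(u_l)$ on $I_l$. Set
$$\rho=\int_0^\ell|f_{\sigma(s)}-f_{\sigma^*(s)}|(\gamma(s))\,ds+\sum_{0<lh<\ell}|f_{\sigma(u_l)}-f_{\sigma(u_{l+1})}|(\gamma(lh)).$$
By Lemma 1(a), $|f_i-f_j|$ changes by a factor at most $e^{2M}$ along an arc of length $2$. Hence the expectation of $\rho$ is at most
$$2h^{-2}e^{2M}\iint_{0<t-s<2}|G(s,t)|\,ds\,dt\le8\ell_0^{-2}e^{6M}D.$$
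For $\varepsilon$ small we can therefore choose the $u_l$ so that $\rho<\varepsilon_0$ and $2M\rho<\min(\delta,1)$.

By Lemma 1(a), $|S_\alpha(\gamma,\sigma)-S_\alpha(\gamma,\sigma^*)|\le M\rho$. By Lemma 1(b), $(\gamma,\sigma^*)$ defines a continuous path in $\Sigma^\flat$, from some $y^{(k)}$ to some $x^{(j)}$. The jumps of $F$ along this path total at most $M\rho$.

Extend the path by the lifts of the segments $[o,y]$ and $[x,o]$. We obtain a class $\beta$ with $\partial\beta=o^{(j)}-o^{(k)}$ and
$$|Z(\beta)-\phi_k(y)-S(\gamma,\sigma^*)+\phi_j(x)|\le M\rho .$$
Thus $S(\gamma,\sigma)$ is within $2M\rho<\delta$ of $\phi_j(x)-\phi_k(y)+Z(\beta)$.

Finally, $\int_\beta\alpha^\nu$ differs from $S_{\alpha^\nu}(\gamma,\sigma)$ by at most $1$ plus the contributions of two segments in $Q$. So $\|\beta\|\le R$, with $C_0$ independent of $\delta$. ∎

## 4. The flow

Let $d_H(\sigma,\tilde\sigma)$ be the Lebesgue measure of $\{\sigma\ne\tilde\sigma\}$. Norms of $\dot\gamma$ refer to the Euclidean coordinate of $\mathcal U$.

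**Proposition 5.** There is a constant $C$, depending only on $A_0$, $T$ and $Q$, with the following property. For each path as in Theorem A there exist $\delta,K>0$, a compact set $Q'\subset\mathcal U$, and Lipschitz paths $\gamma_\tau^\sigma:[0,1]\to Q'$ from $y(\tau)$ to $x(\tau)$, indexed by $\tau\in[0,L]$ and by all labellings $\sigma$, such that:

1. $\gamma_0^\sigma\equiv o$ and $\|\dot\gamma_\tau^\sigma\|_\infty\le K$;
2. $\|\dot\gamma_\tau^\sigma-\dot\gamma_{\tilde\tau}^{\tilde\sigma}\|_{L^1}\le K\big(|\tau-\tilde\tau|+d_H(\sigma,\tilde\sigma)\big)$;
3. $|\xi(\tau)-S(\gamma_\tau^\sigma,\sigma)|\ge\delta$.

*Proof.* **Step 1: the constants and the equation.** Write $x',y',\xi'$ for the $\tau$-derivatives, and put
$$v_0=\frac{y'}{\mathbf e(y)}\,\omega_0+\frac{x'}{\mathbf e(x)}\,\omega_1 .$$
By Lemma 3 there is $C_1$, depending only on $A_0$, $T$ and $Q$, such that $|dS_\alpha[v_0]|\le C_1$ whenever $\gamma$ has its endpoints in $Q$. Set
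$$C=\max\{C_0,\ C_1+2(M+1)(1+C_1)\}.$$

Now take a path satisfying (2). Condition (2) consists of finitely many inequations, each on a compact interval of $\tau$. So there is $\delta>0$ with
$$\operatorname{dist}\big(\xi(\tau),\mathcal Z_{C(1+\tau)}(x(\tau),y(\tau))\big)\ge2\delta\quad\text{for all }\tau. \tag{7}$$
Take $\varepsilon$ from Lemma 4. For fixed $\sigma$, consider the equation
$$\partial_\tau\gamma=\mathcal X:=(v_0+\kappa v)\,\mathbf e(\gamma),\qquad\gamma_0\equiv o, \tag{8}$$
where
$$\kappa=\big(\xi'-dS[v_0]\big)\,\frac{\overline J}{\max(|J|,\varepsilon/2)^2},\qquad J=dS[v].$$

**Step 2: a Lipschitz estimate.** Compare two labelled paths that lie in a fixed compact disc and have speeds below a fixed bound. Put
$$\rho=|\gamma(0)-\tilde\gamma(0)|+\|\dot\gamma-\dot{\tilde\gamma}\|_{L^1}+d_H(\sigma,\tilde\sigma),$$
$$\rho(s)=\rho+|\dot\gamma(s)-\dot{\tilde\gamma}(s)|+1_{\sigma(s)\ne\tilde\sigma(s)}.$$
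Then $\int_0^1\rho(s)\,ds\le2\rho$. Each quantity in the following list is bounded, and its two values differ as stated.

* The values of $\gamma(s)$, $a(s)$ and $v_0(s)$ differ by $O(\rho)$. Those of $\dot a=|\dot\gamma|/|\mathbf e(\gamma)|$ and $\dot v_0$ differ by $O(\rho(s))$.
* The values of $c(s,t)$ differ by $O(\rho(s)+\rho(t))$. Indeed, for fixed labels $c$ is a smooth function of $\gamma(t)$.
* By (4) and (5), the values of $v(s)$ differ by $O(\rho)$, and those of $\dot v(s)$ by $O(\rho(s))$.
* The values of $dS[v]=\int_0^1\big(f_{\sigma(s)}(\gamma)\,\dot v+v\,df_{\sigma(s)}(\dot\gamma)\big)ds$ differ by $O(\rho)$. The same holds for $dS[v_0]$.
* The values of $\kappa$ differ by $O(\rho)$, since $J\mapsto\overline J/\max(|J|,\varepsilon/2)^2$ is bounded and Lipschitz.

Consequently
$$|\mathcal X-\tilde{\mathcal X}|(s)=O(\rho),\qquad|\partial_s\mathcal X-\partial_s\tilde{\mathcal X}|(s)=O(\rho(s)). \tag{9}$$

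With $\tilde\sigma=\sigma$, this shows that $\mathcal X$ is locally Lipschitz in the Banach space of Lipschitz paths. It depends on $\tau$ only linearly, through bounded measurable scalar coefficients. Picard iteration therefore gives a unique maximal solution of (8).

At $s=0$ the equation reads $\partial_\tau\gamma(0)=y'\,\mathbf e(\gamma(0))/\mathbf e(y)$, so $\gamma_\tau(0)=y(\tau)$ by uniqueness. Likewise $\gamma_\tau(1)=x(\tau)$.

**Step 3: global existence.** Since $|J|\ge D/2$ by Lemma 2, along the solution we have
$$|\kappa|\le2(1+C_1)/\varepsilon,\qquad|\kappa|D\le2(1+C_1). \tag{10}$$
Thus $|v_0+\kappa v|$ is uniformly bounded. The metric is complete, so all the paths stay in one compact disc $Q'$.

On $Q'$, the bounds $|\dot v|\le\dot a$ and $\dot v_0=O(1+\dot a)$ give $|\partial_s\mathcal X|=O(1+|\dot\gamma|)$. Gronwall's lemma bounds $\|\dot\gamma_\tau\|_\infty$ uniformly in $\sigma$ and $\tau\le L$. Hence the solution exists on $[0,L]$ and satisfies property 1.

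Integrate (9) over $s$ and apply Gronwall's lemma again. Together with the bound on $\partial_s\mathcal X$, this gives property 2.

**Step 4: avoidance.** By Lemma 2 and the second bound in (10),
$$|\partial_\tau S_{\alpha^\nu}|\le C_1+(M+1)|\kappa|D\le C .$$
Hence $|S_{\alpha^\nu}|\le C\tau$. It is essential that this bound does not involve $\varepsilon$.

Put $\zeta=\xi-S(\gamma_\tau,\sigma)$, and suppose $|\zeta(\tau)|\le\delta$. By (7), $S$ is then at distance at least $\delta$ from $\mathcal Z_{C(1+\tau)}$. Since $C_0+C\tau\le C(1+\tau)$, Lemma 4 gives $D\ge\varepsilon$. Therefore $|J|\ge\varepsilon/2$, and
$$\partial_\tau\zeta=\xi'-dS[v_0]-\kappa J=0.$$
So the Lipschitz function $\zeta$ has zero derivative almost everywhere on $\{|\zeta|\le\delta\}$. Also $|\zeta(0)|=\xi_0\ge2\delta$, because $0\in\mathcal Z_0(o,o)$. Property 3 follows. ∎

## 5. Proof of Theorem A

**The expansion.** The eigenvalues of $A_0$ are single-valued on $\mathcal U$, so $A_0$ preserves a complete flag depending meromorphically on the point. The flag extends holomorphically, since the flag variety is projective. Holomorphic vector bundles on $\mathcal U$ are trivial and their extensions split. So a holomorphic gauge transformation, independent of $\hbar$, puts (1) in the form
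$$\partial_zY=(\eta\Lambda+B)Y,\qquad\Lambda\,dz=\sum_i\lambda_iP_i,\qquad B=\eta\,\mathcal N(z)+\sum_{l\ge0}\eta^{-l}B_l(z). \tag{11}$$
Here the $P_i$ are constant diagonal projectors, $\mathcal N$ is strictly upper triangular, and the last sum is finite. It suffices to treat (11).

For $\mathbf i=(i_0,\dots,i_m)$ and $\mathbf t\in\mathcal U^m$, with $t_0=y$ and $t_{m+1}=x$, put
$$S_{\mathbf i}(\mathbf t)=\sum_{k=0}^m\varphi_{i_k}(t_{k+1},t_k),\qquad b_{\mathbf i}(\mathbf t,\eta)=P_{i_m}B(t_m)P_{i_{m-1}}\cdots B(t_1)P_{i_0}.$$
Iterated variation of constants gives
$$U=\sum_{m\ge0}\sum_{\mathbf i}\int e^{\eta S_{\mathbf i}(\mathbf t)}\,b_{\mathbf i}(\mathbf t,\eta)\,dt_1\cdots dt_m, \tag{12}$$
where the $t_k$ are ordered along the segment $[y,x]$.

A product containing $N$ consecutive factors $\mathcal N$, separated only by diagonal matrices, vanishes. So $b_{\mathbf i}$ is a Laurent polynomial in $\eta$ of degree at most $d_m=m-\lfloor m/N\rfloor$. For the $t_k$ in a compact set and $|\eta|\ge1$, we have $|b_{\mathbf i}|\le K_1^{m+1}|\eta|^{d_m}$.

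The function $\widehat b_{\mathbf i}(\mathbf t,\zeta)=\int_1^\infty e^{-\zeta\eta}b_{\mathbf i}\,d\eta$ extends to the Riemann surface of $\log\zeta$. To extend it, integrate along the unit circle to argument $-\arg\zeta$, and then radially. For $\log\zeta$ in a bounded set this gives
$$|\widehat b_{\mathbf i}(\mathbf t,\zeta)|\le K_2^{m+1}\,d_m!. \tag{13}$$

**The chains.** Write $q(\tau)=(x(\tau),y(\tau),\xi(\tau))$, and take the family of Proposition 5. For $\tilde q=(\tilde x,\tilde y,\tilde\xi)$ in a ball $\mathcal B_\tau$ around $q(\tau)$, replace $\gamma_\tau^\sigma(s)$ by
$$\gamma_\tau^\sigma(s)+s(\tilde x-x(\tau))+(1-s)(\tilde y-y(\tau)).$$
This path goes from $\tilde y$ to $\tilde x$. We choose the radius of the balls small and independent of $\tau$. Then the new paths stay in a compact set, and the bounds in properties 1 and 2 hold with a larger $K$. Moreover $\tilde\xi-S$ differs from its value at $\tilde q=q(\tau)$ by less than $\delta/2$.

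Define $\log(\tilde\xi-S)$ by continuity from $\log\xi_0\in\mathbb R$. It is uniformly bounded, because $\xi-S$ is uniformly Lipschitz in $\tau$ and has modulus at least $\delta$.

Let $\Delta_m=\{0\le s_1\le\dots\le s_m\le1\}$. For $\mathbf s\in\Delta_m$, let $\sigma(\mathbf s)$ be the labelling equal to $i_k$ on $(s_k,s_{k+1})$. Using the modified paths, define
$$H_{\tau,\mathbf i}:\Delta_m\to\mathcal U^m,\qquad t_k=\gamma_\tau^{\sigma(\mathbf s)}(s_k).$$
We have $d_H(\sigma(\mathbf s),\sigma(\tilde{\mathbf s}))\le\sum|s_k-\tilde s_k|$, so this map is Lipschitz in $(\tau,\mathbf s)$. It sends the face $s_k=s_{k+1}$ into $\{t_k=t_{k+1}\}$, for $0\le k\le m$. It also satisfies
$$S_{\mathbf i}(H_{\tau,\mathbf i}(\mathbf s))=S(\gamma_\tau^{\sigma(\mathbf s)},\sigma(\mathbf s)).$$

We claim that almost everywhere
$$|\det(\partial t_k/\partial s_l)|\le(3K)^m. \tag{14}$$
The determinant is unchanged if the $t_k$ are replaced by the increments
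$$t_k-t_{k-1}=\int_{s_{k-1}}^{s_k}\dot\gamma_\tau^{\sigma(\mathbf s)}(s)\,ds.$$
Change one coordinate $s_l$ by $h$. The change of integrand alters the increments by at most $K|h|$ in total, by property 2. The change of limits alters them by at most $2K|h|$ in total, by property 1. So each column of their Jacobian matrix has $\ell^1$-norm at most $3K$. Hadamard's inequality gives (14).

**The continuation.** For $\tilde q\in\mathcal B_\tau$ set
$$u_\tau(\tilde q)=\sum_{m\ge0}\sum_{\mathbf i}\int_{\Delta_m}H_{\tau,\mathbf i}^*\Big(\widehat b_{\mathbf i}\big(\mathbf t,\tilde\xi-S_{\mathbf i}(\mathbf t)\big)\,dt_1\wedge\dots\wedge dt_m\Big).$$
Each term is holomorphic in $\tilde q$. By (13) and (14), the series is dominated by
$$\sum_m(nK_2)^{m+1}(3K)^m\,\frac{d_m!}{m!}\le\sum_m\frac{(nK_2)^{m+1}(3K)^m}{\lfloor m/N\rfloor!}<\infty .$$
So $u_\tau$ is holomorphic on $\mathcal B_\tau$. At $\tau=0$ the modified paths are straight segments. Hence $u_0=\widehat U$ near $q(0)$, by (12) and Fubini's theorem.

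Suppose $\tilde q\in\mathcal B_\tau$ for all $\tau\in[\tau_1,\tau_2]$. The maps $H_{\tau,\mathbf i}$ form a Lipschitz homotopy, which lifts to the cover of $\{S_{\mathbf i}\ne\tilde\xi\}\subset\mathcal U^m$ on which $\log(\tilde\xi-S_{\mathbf i})$ is defined. The integrand is a holomorphic form of top degree on this cover, so it is closed. Its pull-back to each side face vanishes, because $t_k=t_{k+1}$ there and $t_0,t_{m+1}$ are constant. Stokes' theorem gives $u_{\tau_1}(\tilde q)=u_{\tau_2}(\tilde q)$.

Thus $(u_\tau)$ is an analytic continuation of $\widehat U$ along $q$. ∎

The chains do not depend on $A_1,\dots,A_d$. The continuation is therefore holomorphic in any parameter on which these matrices depend holomorphically.

## 6. Proof of Theorem B

Now $\prod_i(A_0-\lambda_i)=0$ identically, so we can take $\mathcal N=0$ in (11). Steps 1 and 2 are classical (compare [CRSS] and [H]); we include the short proofs.

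**Step 1: formal solutions.** A series $e^{\phi_i/\hbar}\sum_k\Psi_k\hbar^k$ solves (11) exactly when
$$(\Lambda-\phi_i')\Psi_0=0,\qquad(\Lambda-\phi_i')\Psi_{k+1}=\Psi_k'-\sum_lB_l\Psi_{k-l}.$$
The $(I-P_i)$-component determines $(I-P_i)\Psi_{k+1}$. The $P_i$-component is a linear differential equation for $P_i\Psi_k$, whose homogeneous part does not depend on $k$. We solve it with $P_i\Psi_k(o)=\delta_{k0}P_i$.

Let $\Phi$ be the sum over $i$ of the resulting series $\sum_k\Psi_k\hbar^k$. Its constant term is block diagonal and invertible, and $\Phi$ transforms (11) into $\hbar\,\partial_zY=\Lambda Y$. For this diagonal system, the formal solutions with exponential factor $e^{\phi_i/\hbar}$ have constant coefficients in the range of $P_i$. Hence the $W_i$ exist, are unique, and are given in this gauge by
$$W_i(x,y)=\Phi(x)P_i\Phi(y)^{-1}.$$

Take a disc $|z|<R$ that contains $Q$ and is relatively compact in $\mathcal U$. The Nagumo norms $\|f\|_k=\sup|f(z)|(1-|z|/R)^k$ satisfy
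$$\|f'\|_{k+1}\le\frac{e(k+1)}R\|f\|_k,\qquad\Big\|\int_o^zf\Big\|_k\le R\|f\|_k,\qquad\|f\|_{k+1}\le\|f\|_k .$$
The recursion and variation of constants give
$$\|\Psi_{k+1}\|_{k+1}\le K_3(k+1)\max_{l\le k}\|\Psi_l\|_l.$$
So $\Phi$ is Gevrey of order 1, uniformly on smaller discs. This class is stable under products and inversion. Enlarge $Q$ slightly, so that the given $x,y$ are interior points. There is then $r>0$ such that every $\widehat W_i(x,y,\zeta)$ is holomorphic near $Q\times Q\times\{|\zeta|\le2r\}$.

**Step 2: the local form of $\widehat U$.** For real $\eta\ge1$ put $\mathcal Lf=f_0+\int_0^re^{-\eta\zeta}\widehat f(\zeta)\,d\zeta$. The operator $\mathcal L$ commutes with $\partial_x$ and with multiplication by functions of $x$. Integration by parts gives $\mathcal L(\hbar f)=\eta^{-1}\mathcal Lf+O(e^{-r\eta})$.

Therefore $\sum_je^{\eta\varphi_j}\mathcal LW_j$ equals $I$ at $x=y$, and solves (11) up to an error $O(\eta\,e^{-(r-\max|\varphi_j|)\eta})$. We also have $|U|\le K_4e^{K_4\eta|x-y|}$. By variation of constants, the sum differs from $U$ by $O(e^{-r\eta/2})$ when $x,y$ are close to $o$. The Borel transform of this difference is holomorphic for $\operatorname{Re}\xi>-r/2$.

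We now use two identities. First, $\int_1^\infty e^{-t\eta}d\eta=1/t+(\text{entire})$. Second,
$$\int_0^r\frac{\widehat f(\zeta)}{\zeta+t}\,d\zeta=-\widehat f(-t)\log t+(\text{holomorphic in }|t|<r).$$
For $x,y$ close to $o$ and $|\xi|<r/2$, they give
$$\widehat U=\sum_j\left(\frac{W_j|_{\hbar=0}}{\xi-\varphi_j}-\widehat W_j(x,y,\varphi_j-\xi)\log(\xi-\varphi_j)\right)+\text{holomorphic}. \tag{15}$$

**Step 3: continuation.** Fix $\xi_0\in(0,r/2)\setminus Z(\Gamma)$ and put $q_0=(o,o,\xi_0)$. The hypersurfaces $\xi=\varphi_j(x,y)$ are distinct. So the domain of (15) contains a loop $\mathfrak l$ at $q_0$ with winding number $1$ around the $i$-th hypersurface and $0$ around the others. By (15), continuation along $\mathfrak l$ changes $\widehat U$ by
$$-2\pi\sqrt{-1}\;\widehat W_i(x,y,\varphi_i(x,y)-\xi). \tag{16}$$
This function is holomorphic on the connected set $\mathcal O=\{x,y\in\operatorname{int}Q,\ |\varphi_i-\xi|<2r\}$.

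Choose $L_0$ such that each point of $\mathcal O$ can be joined to $q_0$ in $\mathcal O$ by a path of length less than $L_0-\operatorname{length}(\mathfrak l)-1$. Put $C'=C(1+L_0)$.

Let $\zeta(t)$ be an allowed path for the family $\Omega$ of Theorem B. We may assume that its length exceeds $r$. Join $q_0$ to $(x,y,\varphi_i(x,y)-\zeta(r))$ by a path $\mathfrak m$ in $\mathcal O$ as above.

The condition $\xi\in\mathcal Z_{C'}(x,y)$ defines finitely many complex hypersurfaces, and the endpoints of $\mathfrak l$ and $\mathfrak m$ lie on none of them. They have real codimension two. After a small perturbation with fixed endpoints, $\mathfrak l$ and $\mathfrak m$ therefore avoid them and have total length at most $L_0$.

Consider the path $\mathfrak m$, and the path $\mathfrak l$ followed by $\mathfrak m$. Extend each by $t\mapsto(x,y,\varphi_i(x,y)-\zeta(t))$ for $t\ge r$, and parametrize by arc length. Both paths satisfy (2), because $C(1+L_0+t)\le C'(1+t)$. By Theorem A, $\widehat U$ continues along both. By (16), the difference of the two continuations continues $\widehat W_i(x,y,\cdot)$ along $\zeta$.

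All the estimates are locally uniform in a parameter, which gives the last assertion of the theorem. ∎

## 7. Voros symbols and perturbation series

We use two results of Kamimoto and Sauzin [KaS, Theorem 1.3 and §5].

* **Substitution.** Resurgent series form a ring. Substituting resurgent series without constant term into a convergent power series gives a resurgent series. In particular, a resurgent series with nonzero constant term has a resurgent inverse.
* **Implicit functions.** Let $\Theta(\hbar,w)=\sum_l\Theta_l(\hbar)w^l$, with all $\Theta_l$ $\Omega$-resurgent. Let $X_\Omega$ be the Riemann surface of [KaS] on which their Borel transforms are holomorphic. Suppose that for each compact subset of $X_\Omega$ there is $K$ such that $K^{l+1}$ bounds both $|\Theta_l(0)|$ and $|\widehat\Theta_l|$ on that subset. If $\Theta(0,0)=0$ and $\partial_w\Theta(0,0)\ne0$, then the solution $w\in\hbar\mathbb C[[\hbar]]$ of $\Theta(\hbar,w)=0$ is resurgent.

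We return to the original gauge of (1).

### Proof of Corollary C

**Part 1.** A loop in $\Sigma$ gives a deck transformation $g$ and a sheet $i$ with $(gy)^{(i)}=y^{(i)}$. Then $W_i(gy,y)=\mathsf V\,W_i(y,y)$, and $W_i(y,y)$ is a projector of rank one. Hence $\mathsf V=\operatorname{tr}W_i(gy,y)$ for every $y$. Apply Theorem B, with $y$ in a small disc and with $Q$ containing this disc and its image under $g$.

Define $j'$ by $(gy)^{(j)}=y^{(j')}$. Then $\phi_j(gy)=\phi_{j'}(y)+Z(\beta_j)$, for a fixed class $\beta_j$ with $\partial\beta_j=o^{(j')}-o^{(j)}$. Also $\varphi_i(gy,y)$ is the period of the loop. So the points of $\Omega_t$ have the form
$$\phi_k(y)-\phi_{j'}(y)+Z(\beta),\qquad\partial\beta=o^{(k)}-o^{(j')},\qquad\|\beta\|=O(1+t).$$
Those with $j'=k$ are closed periods. The others are nonconstant holomorphic functions of $y$, so for almost every $y$ they miss any given rectifiable path. Since $\mathsf V$ does not depend on $y$, they can be discarded.

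**Part 2.** Use the companion system for $(\psi,\hbar\psi',\dots,\hbar^{N-1}\psi^{(N-1)})$. Then
$$e^{-\varphi_i(x,y)/\hbar}\psi(x)=W_i(x,y)_{1N}\big/W_i(y,y)_{1N}.$$
The constant term of $W_i(y,y)$ is the projector $\prod_{j\ne i}(A_0-\lambda_j)/(\lambda_i-\lambda_j)$. For a companion matrix its $(1,N)$ entry is $\prod_{j\ne i}dx/(\lambda_i-\lambda_j)$, which is nonzero. Theorem B and the substitution theorem finish the proof. ∎

### Proof of Theorem D

Apply Theorem B to the companion system, with $E$ as the parameter. Neither $A_0$ nor $T$ depends on $E$.

Let $u=\sum_lu_l(x,E)\hbar^l$ be the solution of
$$u^2+\hbar u'=V-\hbar E,\qquad u_0=-x+O(x^2).$$
By induction, for $l\ge1$ the coefficient $u_l$ is polynomial in $E$ and has a pole of order at most $2l-1$ at $x=0$. The Voros symbol of a small loop around $x=0$ is $\mathsf V(E,\hbar)=e^{2\pi\sqrt{-1}\,\nu}$, where
$$\nu(E,\hbar)=\sum_{l\ge1}\hbar^{l-1}\operatorname{Res}_{x=0}u_l=\frac{E-1}2+O(\hbar).$$

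We first check the classical quantization condition $\nu(E_k(\hbar),\hbar)=k$. Put $x=\hbar^{1/2}q$. The Rayleigh–Schrödinger eigenfunction has the form
$$e^{-q^2/2}\sum_l\hbar^{l/2}p_l(q),$$
with polynomials $p_l$ and $\deg p_0=k$. Let $h$ be its logarithmic derivative, expanded in $\mathbb C((q^{-1}))[[\hbar^{1/2}]]$. It equals $-q+p_0'/p_0$ plus derivatives of rational functions. So its coefficient of $q^{-1}$ is $k$.

By the bound on the pole orders, $\tilde h=\hbar^{-1/2}u(\hbar^{1/2}q,E_k(\hbar),\hbar)$ lies in the same ring. Its coefficient of $q^{-1}$ is $\nu(E_k(\hbar),\hbar)$. Both $h$ and $\tilde h$ solve
$$h^2+\partial_qh=\hbar^{-1}V(\hbar^{1/2}q)-E_k(\hbar),$$
and both reduce to $-q+O(q^{-1})$ at $\hbar=0$.

If $h\ne\tilde h$, the lowest nonzero coefficient $f$ of $h-\tilde h$ in $\hbar^{1/2}$ would satisfy $f'=(2q+O(q^{-1}))f$. Comparing degrees in $q$ shows that this is impossible. So $h=\tilde h$, and the quantization condition follows.

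Now put
$$\Theta(\hbar,w)=\mathsf V(2k+1+w,\hbar)-1=e^{\pi\sqrt{-1}\,w}-1+O(\hbar).$$
By Theorem B and the trace formula for $\mathsf V$, this series is $\Omega$-resurgent for a single $\Omega$, holomorphically in $|w|<1$. Cauchy's inequalities in $w$ give the bounds required by the implicit function theorem. Moreover $\Theta(0,0)=0$ and $\partial_w\Theta(0,0)\ne0$.

The equation $\Theta(\hbar,w)=0$ has a unique solution in $\hbar^{1/2}\mathbb C[[\hbar^{1/2}]]$. By the implicit function theorem, this solution lies in $\hbar\mathbb C[[\hbar]]$ and is resurgent. By the quantization condition, it equals $E_k(\hbar)-2k-1$. ∎
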